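\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\X{\mathbb{X}}
\def\eps{\varepsilon}
\def\al{\alpha}
\def\nn{\mathbf{n}}
\def\kk{\mathbf{k}}
\def\LL{\mathcal{L}}
\def\PP{\mathcal{P}}
\def\RR{\mathcal{R}}
\def\TT{\mathcal{T}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[No splash singularities for two-fluid interfaces]{No splash singularities for two-fluid interfaces in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the interface between two ideal fluids of positive densities cannot touch itself as long as it stays locally smooth and the vorticity of the fluids stays bounded. This holds in every dimension, and no a priori bound on either velocity is needed. For planar flows and for irrotational flows, the only assumption at positive times is the regularity of the interface. The theorems of Fefferman--Ionescu--Lie and Coutand--Shkoller cover irrotational planar flows in which one velocity is assumed to remain smooth. For irrotational flows we also improve the double exponential lower bound on the chord-arc constant to a single exponential.
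\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

This paper is about whether two portions of the interface between two ideal fluids can collide while the interface itself remains smooth. For one fluid bounded by vacuum they can \cite{CCFGG}. Fefferman--Ionescu--Lie \cite{FIL} showed that a second fluid prevents such a ``splash'' if the flow is planar, the fluids are irrotational, and one of the two velocities is known to remain smooth. We extend their theorem in all three respects.

Let $n\geq 2$. The fluids fill the cylinder $\X:=(\R/2\pi\mathbb{Z})^{n-1}\times\R$, whose points are denoted by $\xi$. The interface is $\Gamma_t=z(\Sigma,t)$, where $\Sigma$ is a fixed closed Riemannian manifold of dimension $n-1$ and $z(\cdot,t):\Sigma\to\X$ is an embedding. We do not require $\Sigma$ to be connected, so drops and bubbles are allowed, as well as overturning waves. The complement of $\Gamma_t$ is the disjoint union of two open sets $\Omega^1(t),\Omega^2(t)$, each with boundary $\Gamma_t$. Let $\nu$ be the unit normal pointing into $\Omega^2(t)$ and let $\kappa=\dv_{\Gamma_t}\nu$ be the mean curvature. The velocities $u^j$ and the pressures $P^j$, $j\in\{1,2\}$, satisfy
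\begin{equation}\label{syst}
\begin{cases}
\rho^j(\partial_tu^j+u^j\cdot\nabla u^j)+\nabla P^j=-g\rho^je_n,\qquad \dv u^j=0&\text{ in }\Omega^j(t),\\
(\partial_tz-u^j)\cdot\nu=0,\qquad P^1-P^2=\sigma\kappa&\text{ on }\Gamma_t.
\end{cases}
\end{equation}
The densities $\rho^1,\rho^2$ are positive constants. The gravity $g$ and the surface tension $\sigma$ are arbitrary real constants. The modified pressures $p^j:=P^j+g\rho^j\xi_n$ absorb the gravity term in the Euler equations, and their jump is
\begin{equation}\label{jump}
p^1-p^2=J:=\sigma\kappa+g(\rho^1-\rho^2)z_n\qquad\text{ on }\Gamma_t.
\end{equation}
We write $u,p,\rho$ for the functions equal to $u^j,p^j,\rho^j$ in $\Omega^j(t)$. The vorticity $\omega=\curl u$ is computed inside each fluid, so it does not include the vortex sheet on $\Gamma_t$.

We recall briefly what is known.

\subsubsection{Local regularity} When $\sigma>0$ the two-fluid problem is locally well-posed. See Ambrose \cite{Am} and Ambrose--Masmoudi \cite{AmMa} for irrotational flows, and Cheng--Coutand--Shkoller \cite{ChCoSh} and Shatah--Zeng \cite{ShZe} for flows with vorticity.

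\subsubsection{Formation of singularities} Splash singularities for water waves, which correspond to $\rho^2=0$, were constructed by Castro--C\'ordoba--Fefferman--Gancedo--G\'omez-Serrano \cite{CCFGG,CCFGG2}. Coutand--Shkoller \cite{CoSh1} extended the construction to three dimensions and to nonzero vorticity. C\'ordoba--Enciso--Hernandez \cite{CEH} found a related singularity for the plasma--vacuum problem. For two fluids there are stationary solutions with a self-touching $C^{2,\alpha}$ interface, due to C\'ordoba--Enciso--Grubic \cite{CEG}.

\subsubsection{Absence of splash singularities} The closest earlier works are \cite{FIL} and Coutand--Shkoller \cite{CoSh2}. Both treat irrotational fluids in the plane. Besides the regularity of the interface, both assume uniform bounds on derivatives of the trace of one velocity field. The lower bound on the chord-arc constant in \cite{FIL} has the form $e^{-Ce^{Ct}}$. Planar variants in which one fluid is viscous were studied by Bulut \cite{Bu} and, with a magnetic field, by Hao \cite{Hao}, again under a priori bounds on one velocity. We know of no earlier result for \eqref{syst} in dimension $n\geq3$, or with vorticity, or without such bounds.

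\subsection{The main theorems}\label{MainStatement}

A solution of \eqref{syst} on $[0,T)$ is called \emph{regular} if $z$ is $C^3$, the functions $u^j,p^j$ are $C^2$ in space and time up to the interface, and the norms $\|u\|_{L^2}$, $\|u\|_{L^\infty}$, $\|p\|_{L^\infty}$, $\|\nabla p\|_{L^\infty}$ are bounded on compact subintervals of $[0,T)$. These assumptions are qualitative and do not enter the constants below. Self-intersection is measured by the chord-arc constant
\begin{equation*}
F(t):=\inf_{\al\neq\al'\in\Sigma}\frac{\dist_\X(z(\al,t),z(\al',t))}{\min(1,\dist_\Sigma(\al,\al'))}.
\end{equation*}

\begin{theorem}\label{MainThm}
Let $n\geq2$ and $\rho^1,\rho^2>0$, and consider a regular solution of \eqref{syst} on $[0,T)$, $T<\infty$. Assume that the following hold for some $A\geq1$.
\begin{itemize}
\item The interface is locally smooth: for all $t\in[0,T)$ and all $\eta$ tangent to $\Sigma$,
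\begin{equation}\label{zsmooth}
\|z\|_{C^3(\Sigma\times[0,T))}\leq A,\qquad |dz(\eta)|\geq|\eta|/A,\qquad\|\sigma\kappa(t)\|_{C^2(\Sigma)}\leq A.
\end{equation}
\item The initial data satisfy
\begin{equation}\label{data}
F(0)\geq 1/A,\qquad\|u(0)\|_{L^2}+\|u(0)\|_{L^\infty}\leq A.
\end{equation}
\item The vorticity is bounded:
\begin{equation}\label{vort}
\sup_{t\in[0,T)}\|\omega(t)\|_{L^\infty}\leq A.
\end{equation}
\end{itemize}
Then
\begin{equation}\label{quant}
\inf_{t\in[0,T)}F(t)\geq c(A,T)>0,
\end{equation}
where $c(A,T)$ depends only on $A,T$ and $\Sigma,\sigma,g,\rho^1,\rho^2$.

If $n=2$, or if $\omega(0)=0$, it is enough to assume \eqref{vort} at $t=0$.
\end{theorem}

The last sentence holds because the vorticity is transported when $n=2$, and because irrotational flows remain irrotational. In these two cases, therefore, the interface can touch itself only by losing smoothness. The theorem excludes contact at a point, along a set of positive measure, and between any number of sheets at once.

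For irrotational flows we obtain an explicit rate.

\begin{theorem}\label{RateThm}
Consider a regular irrotational solution on $[0,T)$, $T\leq\infty$, that satisfies \eqref{zsmooth}--\eqref{data} and one of the two conditions
\begin{equation*}
\text{\rm (a)}\quad\|u^1\circ z\|_{C^2(\Sigma\times[0,T))}\leq A,\qquad\qquad\text{\rm (b)}\quad\|z\|_{C^6(\Sigma\times[0,T))}\leq A.
\end{equation*}
Then
\begin{equation}\label{rate}
F(t)\geq C^{-1}e^{-Ct}\qquad\text{ for all }t\in[0,T),
\end{equation}
where $C$ depends only on $A,\Sigma,\sigma,g,\rho^1,\rho^2$.
\end{theorem}

\begin{remark}\label{remarks}
(i) The setting of \cite[Theorem 1.1]{FIL} is $n=2$, $\Sigma=\R/2\pi\mathbb{Z}$, $\omega=0$, with $z$ bounded in $C^4$, $u^1\circ z$ bounded in $C^3$, and $u^2(0)$ bounded on $\Gamma_0$. These hypotheses imply \eqref{zsmooth} and (a). They also imply \eqref{data}, by the maximum principle and the exponential decay of periodic harmonic functions of finite energy. The chord-arc constant used there is comparable to $F$. So Theorem \ref{MainThm} deletes the hypothesis on $u^1$ from that result, and Theorem \ref{RateThm} improves its bound without adding a hypothesis.

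(ii) No argument confined to a neighborhood of the gap can improve \eqref{rate}. Let $g=0$ and $\lambda=\sqrt{\rho^2/\rho^1}$. The velocities $u^2=(x,-y)$ in $\{|y|<e^{-t}\}$ and $u^1=(\lambda x,-\lambda y\pm(\lambda-1)e^{-t})$ in $\{\pm y>e^{-t}\}$ solve \eqref{syst} in the plane, with suitable pressures. They are locally bounded in every $C^k$, uniformly in time, and the gap closes exponentially. We do not know whether a periodic solution attains this rate.

(iii) For rotational flows in dimension $n\geq3$ we have not been able to remove \eqref{vort}. It holds for any solution that stays smooth up to the moment of contact. A counterexample would therefore combine a splash with a blowup of the vorticity; for recent constructions of Euler blowup see \cite{ABC,Zh} and the references there. We also note that the constant in \eqref{quant} comes from a compactness argument and is not explicit.
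\end{remark}

\subsubsection{Main ideas} A thin layer of thickness $h$ and tangential velocity $V$ obeys, approximately,
\begin{equation*}
\partial_th+\dv(hV)=0,\qquad\partial_tV+V\cdot\nabla V=-\nabla p/\rho.
\end{equation*}
A Burgers equation of this kind appears in \cite{FIL}, where it gives a bound on $V$. The Riccati equation for its derivative is central in \cite{CoSh2}. A bound on $V$ is not by itself an obstruction: the gap $h=\delta(t)+x^2$ with $\delta'=-\sqrt\delta$ closes in finite time, and $V=\sqrt\delta\,x/h$ is bounded.\footnote{In subsection 2.4 of the arXiv version of \cite{FIL}, a change of variables is made with the factors $\beta_m'$ in place of $|\beta'_m|$, although $\beta_1'\beta_2'<0$. This sign appears to affect section 3 there. We have not compared the journal version, and we use no estimate from \cite{FIL}.} What prevents the collapse is that the layer cannot be stretched quickly. We prove a one-sided bound on $\nabla V$ of Oleinik type \cite{Ol}, adapting the least action proof of semiconcavity \cite{CaSi} to flows with vorticity. It requires the pressure gradient to have modulus of continuity $s\log^2(1/s)$. That this modulus is admissible for a second order equation was observed by Loeper \cite{Lo} for the Vlasov--Poisson system.

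The pressure has this regularity next to a thick region of fluid, and so on the outermost sheet of any collapsing stack. The remaining difficulty is that fast particles could be created elsewhere, between two thin layers, and then drain the gap. We exclude this by two global estimates. The Hamilton--Jacobi equation on the interface bounds a $C^{2/3}$ norm $M$ of the potentials by $C(1+\sup|p|)^{1/2}$, in the spirit of the H\"older estimates of Cardaliaguet and Cannarsa--Cardaliaguet \cite{Car,CaCa}. Elliptic estimates that are uniform in the thickness of the layers give $\sup|p|\leq\delta M^2+C_\delta$ for every $\delta>0$.

\subsubsection{Notation} We write $X\lesssim Y$ if $X\leq CY$ with $C$ depending only on $A,\Sigma,\sigma,g,\rho^1,\rho^2$, unless further dependence is stated. We write $X\approx Y$ if $X\lesssim Y\lesssim X$. Lebesgue norms on bounded sets are averaged:
\begin{equation*}
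\|f\|_{q,D}:=\Big(\frac1{|D|}\int_D|f|^q\Big)^{1/q}.
\end{equation*}
We use freely the Calder\'on--Zygmund and Morrey inequalities, and the Schauder and $L^q$ theory of the Neumann problem.

Section \ref{Prelim} contains the equations on the interface, the geometry of thin layers, and the basic elliptic estimate. In section \ref{Pressure} we prove the global bounds. In section \ref{MainProp} we show that a layer next to a sheet with regular pressure cannot collapse. The theorems are proved in section \ref{Completion}.

\section{Proof of the main theorems, I: preliminary reductions}\label{Prelim}

From now on we assume \eqref{zsmooth}--\eqref{vort}. In particular $\|J(t)\|_{C^2(\Sigma)}\lesssim1$.

\subsection{The equations on the interface} Fix one of the fluids and omit the index $j$. By \eqref{syst} there is a vector field $V(\cdot,t)$ on $\Sigma$ with $u\circ z=\partial_tz+dz(V)$. We call its integral curves \emph{boundary trajectories}. For $\eta$ tangent to $\Sigma$ let
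\begin{equation*}
|\eta|_t:=|dz(\eta)|,\qquad v(\eta):=u\cdot dz(\eta),\qquad L(\al,\eta,t):=\tfrac12|\partial_tz+dz(\eta)|^2-p/\rho.
\end{equation*}
Let $\Theta$ be the pull-back to $\Sigma\times[0,T)$ of the form $u\cdot d\xi-(|u|^2/2+p/\rho)\,dt$. We regard $\omega$ as a $2$-form.

\begin{lemma}\label{forms}
For $\zeta,\eta$ tangent to $\Sigma$ we have $\Theta(\zeta,0)=v(\zeta)$ and
\begin{equation}\label{theta}
\Theta(\eta,1)=L(\al,\eta,t)-\tfrac12|\eta-V|_t^2,\qquad d\Theta\big((\zeta,0),(\eta,1)\big)=\omega\big(dz(\zeta),dz(\eta-V)\big).
\end{equation}
Define
\begin{equation}\label{phi}
\phi(\al,t):=\int_0^t\Big(L(\al,0,s)-\tfrac12|V(\al,s)|_s^2\Big)\,ds,\qquad\beta:=v-d\phi.
\end{equation}
Then $\beta(0)=v(0)$ and $|\partial_t\beta|\lesssim|\omega||V|$. For every $C^1$ path $Y$ in $\Sigma$,
\begin{equation}\label{HJ}
\frac{d}{ds}\phi(Y(s),s)=L(Y,\dot Y,s)-\tfrac12|\dot Y-V|_s^2-\beta(\dot Y).
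\end{equation}
\end{lemma}

\begin{proof}
The formulas for $\Theta$ follow from the definitions. The Euler equation reads $\partial_tu+\nabla(|u|^2/2+p/\rho)=-\omega(u,\cdot)$. So the exterior derivative of the ambient form takes the value $\omega(e-su,e'-s'u)$ on the pair $(e,s),(e',s')$, and this gives the formula for $d\Theta$. Since $\partial_t\phi=\Theta(0,1)$, we have $\partial_t\beta(\zeta)=d\Theta((0,1),(\zeta,0))$. For the same reason the left-hand side of \eqref{HJ} equals $\Theta(\dot Y,1)-\beta(\dot Y)$.
\end{proof}

The identities \eqref{theta} hold for any local parametrization of the interface. Suppose that part of it is a graph $y=a(x,t)$ in Euclidean coordinates $(x,y)\in\R^{n-1}\times\R$, and write $u=(u',u_y)$. Taking $x$ as the parameter, we have
\begin{equation}\label{graph1}
u\cdot(-\nabla a,1)=\partial_ta,\qquad V=u',\qquad v=u'+u_y\nabla a.
\end{equation}
Differentiating the first identity along boundary trajectories gives
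\begin{equation}\label{graph2}
\nabla p\cdot(-\nabla a,1)=-\rho\,Q_a(u'),\qquad Q_a(u'):=\partial_t^2a+2u'\cdot\nabla\partial_ta+\nabla^2a(u',u').
\end{equation}
Inside each fluid, $-\Delta p=\rho\tr(\nabla u)^2$.

\subsection{The energy and a weak bound on the pressure} Fix a smooth function $f_0$ of integral $1$, supported in the unit ball centered at the origin of $\X$. By adding a function of time to $p$, we arrange that $\int pf_0=0$.

\begin{lemma}\label{weak}
For all $t$, and all $f\in C^1$ supported in a ball of radius $1$ in $\X$,
\begin{equation*}
\|u(t)\|_{L^2}\lesssim1,\qquad\Big|\int_\X p(t)f\Big|\lesssim\|f\|_{C^1}.
\end{equation*}
\end{lemma}

\begin{proof}
The quantity
\begin{equation*}
\tfrac12\int_\X\rho|u|^2+\sigma|\Gamma_t|+g(\rho^1-\rho^2)\int_{\Omega^1(t)\cap\{|\xi_n|\leq A\}}\xi_n
\end{equation*}
is conserved, since a cutoff at $|\xi_n|\approx R$ produces an error $O(R^{-1/2})$. The last two terms are bounded by \eqref{zsmooth}. This gives the first bound.

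For the second, solve $\Delta\varphi=f-f_0\int f$ on $\X$, treating the horizontal mean and the other Fourier modes separately. We obtain a solution such that $\nabla\varphi$ and $\nabla^2\varphi$ decay exponentially and are $O(\|f\|_{C^1})$, and $\varphi=O(\|f\|_{C^1})$ on $\{|\xi_n|\leq A\}$. Testing the Euler equations with $\nabla\varphi$ gives
\begin{equation*}
\int_\X pf=\frac{d}{dt}\int_\X\rho u\cdot\nabla\varphi-\int_\X\rho\,\nabla^2\varphi(u,u)+\int_{\Gamma_t}J\,\partial_\nu\varphi.
\end{equation*}
The last two terms are $O(\|f\|_{C^1})$. Since $u\in L^2$, there is no flux through the tori $\{\xi_n=\text{const}\}$ with $|\xi_n|>A$. Hence
\begin{equation*}
\int_\X\rho u\cdot\nabla\varphi=(\rho^1-\rho^2)\int_{\Gamma_t}\varphi\,\partial_tz\cdot\nu.
\end{equation*}
By \eqref{zsmooth}, the time derivative of this expression is also $O(\|f\|_{C^1})$.
\end{proof}

\subsection{Sheets, widths and cells} Euclidean coordinates $(x,y)$ are \emph{adapted} to a point $z_0\in\Gamma_{t_0}$ if the origin is $z_0$ and the $y$-axis is normal to $\Gamma_{t_0}$ there. Either orientation is allowed. Let $\delta_0>0$ be a small constant depending only on $n$, to be fixed in the proof of Lemma \ref{divcurl}.

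\begin{lemma}\label{stack}
There are $r_0\in(0,1)$ and $N$, with $r_0,N\approx1$, such that the following holds in any adapted coordinates. There are at most $N$ functions $a_1<a_2<\dots$, defined for $|x|<r_0$ and $t\in[t_0-r_0,t_0+r_0]\cap[0,T)$, with
\begin{equation*}
\|a_k\|_{C^3}\lesssim1,\qquad|\nabla a_k|\leq\delta_0,
\end{equation*}
whose graphs lie in $\Gamma_t$ and cover $\Gamma_t\cap\{|x|<r_0,\,|y|<r_0\}$.
\end{lemma}

\begin{proof}
By \eqref{zsmooth} there is $c\approx1$ such that $z(\cdot,t)$ maps each ball of radius $c$ in $\Sigma$ onto a graph over a tangent plane, in a bi-Lipschitz way and with uniform $C^3$ bounds. Let $z_0=z(\al_0,t_0)$, and let $z(\al,t_0)$ be at distance $O(r_0)$ from $z_0$. We claim that the tangent planes at these two points make an angle $O(\sqrt{r_0})$. This is clear if $\dist(\al,\al_0)\leq c$. Otherwise the images of the balls of radius $c/2$ around $\al_0$ and $\al$ are disjoint. Consider the height above the first piece as a function on the second. It has no zeros, it has bounded second derivatives, and it is $O(r_0)$ at $\al$. So its gradient at $\al$ is $O(\sqrt{r_0})$, which proves the claim.

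Thus, for $r_0$ small, every point of the interface in the cylinder lies on a graph over $\{|x|<r_0\}$ of slope $O(\sqrt{r_0})$, and this graph persists on the stated time interval. Two such graphs are equal or disjoint because $\Gamma_t$ is embedded. Their number is bounded because the area of $\Gamma_t$ is bounded.
\end{proof}

We call these graphs \emph{sheets}. We denote two consecutive sheets by $a<b$ and set $h:=b-a$. Since $h>0$ and $|\nabla^2h|\lesssim1$,
\begin{equation}\label{glaeser}
|\nabla h|\lesssim\sqrt h\qquad\text{ for }|x|\leq r_0/2.
\end{equation}
Each sheet has a bi-Lipschitz parametrization by $z$. Points on different sheets with $|x|\leq r_0/2$ have parameters at distance $\gtrsim1$. Therefore
\begin{equation}\label{hF}
h(x,t)\gtrsim F(t)\qquad\text{ for }|x|\leq r_0/2.
\end{equation}
Conversely, if $F(t_0)$ is small enough, there are adapted coordinates and consecutive sheets with
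\begin{equation}\label{Fh}
a(0,t_0)=0,\qquad h(0,t_0)\lesssim F(t_0).
\end{equation}

Now fix $t$. For $\xi\in\overline{\Omega^j(t)}$, the \emph{width} $w(\xi)$ is the supremum of the radii $s\leq r_0$ of open balls that are contained in $\Omega^j(t)$ and have $\xi$ in their closure. A point of $\Gamma_t$ has one width for each fluid.

Choose $c_0\approx1$ small, and then $\eps_0\approx1$ much smaller than $c_0^2$ and $r_0/N$. A \emph{cell of size $r\leq1$} is a subset $D$ of one of the fluids of one of the following three types.
\begin{itemize}
\item A ball of radius $r$.
\item A \emph{half-cylinder} $\{|x-x_0|<r,\ a<y<a+r\}$, where $a$ is a sheet.
\item A \emph{neck} $\{|x-x_0|<r,\ a<y<b\}$, where $|x_0|\leq r_0/4$, $|a(x_0)|\leq r_0/2$, $h(x_0)\leq\eps_0$ and $r=c_0\sqrt{h(x_0)}$.
\end{itemize}
We write $\lambda D$ for the set obtained by replacing $r$ with $\lambda r$. By \eqref{glaeser}, in a neck
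\begin{equation}\label{neck}
|h/h(x_0)-1|\leq\delta_0,\qquad h\leq r,\qquad w\approx h\approx r^2.
\end{equation}
For the lower bound on $w$, take a ball of radius $h/4$ tangent to one of the sheets and translate it vertically. For the upper bound, note that a ball of radius $2h$ does not fit between the sheets.

Every $\xi\in\overline{\Omega^j(t)}$ belongs to the closure of $\frac18D$ for some cell $D=D(\xi)\subseteq\Omega^j(t)$ with
\begin{equation}\label{cell}
r\approx w(\xi)^{1/2},\qquad w\gtrsim w(\xi)\text{ on }D.
\end{equation}
Indeed, if $\dist(\xi,\Gamma_t)\geq\eps_0/200$ we take a ball of radius $\eps_0/400$. Otherwise we use coordinates adapted to a nearest point of $\Gamma_t$, with $\Omega^j(t)$ above it. We take the neck with $x_0=0$ if the next sheet is at height at most $\eps_0$, and the half-cylinder of size $\eps_0/16$ if not. In particular, if $w(\xi)$ is small then $D(\xi)$ is a neck, $\xi=(0,y)$, $a(0)=0$ and $\nabla a(0)=0$.

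\subsection{Div-curl estimates in cells} In a neck let $\theta:=(y-a)/h$ and $\nn:=(-\nabla a-\theta\nabla h,1)$. In a half-cylinder let $\theta:=0$ and $\nn:=(-\nabla a,1)$. The field $\nn$ is normal to the sheets that bound the cell, and $|\nabla\nn|\lesssim1/r$ by \eqref{glaeser}. For $D'\subseteq D$ let
\begin{equation*}
[f]_{D'}:=\sup_{\xi\neq\xi'\in D'}\big(r/|\xi-\xi'|\big)^{3/4}|f(\xi)-f(\xi')|.
\end{equation*}

\begin{lemma}\label{divcurl}
Let $q\in\{4n,8n\}$ and let $D$ be a cell of size $r$. Let $f,G\in W^{1,q}(D)$ satisfy $f\cdot\nn=G$ on the sheets that bound $D$, with $G=0$ if $D$ is a ball. Then
\begin{equation*}
r\|\nabla f\|_{q,\frac12D}+[f]_{\frac12D}\lesssim\|f\|_{q,D}+\|G\|_{q,D}+r\big(\|\dv f\|_{q,D}+\|\curl f\|_{q,D}+\|\nabla G\|_{q,D}\big).
\end{equation*}
The same holds with $\lambda D$ in place of $D$, for any fixed $\lambda\in(0,1)$.
\end{lemma}

\begin{proof}
Let $W$ be a compactly supported $W^{1,q}$ field on the slab $\R^{n-1}\times[0,H]$, with $W_n=0$ on the boundary. Then
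\begin{equation}\label{CZ}
\|\nabla W\|_{L^q}\leq C_{n,q}\big(\|\dv W\|_{L^q}+\|\curl W\|_{L^q}\big),
\end{equation}
with a constant independent of $H$. To see this, extend $W$ by repeated reflections, with $W_n$ odd and the other components even. Apply the Calder\'on--Zygmund inequality in $\R^n$ after cutting off at height $R$, and let $R\to\infty$.

Let $D$ be a neck and $H=h(x_0)$. The map $\Psi(x,s):=(x,a(x)+sh(x)/H)$ flattens $D$, and $|\nabla\Psi-I|\leq C_n\delta_0$. Let $\chi(x)$ be a cutoff equal to $1$ on $\frac12D$ and supported in $\{|x-x_0|<r\}$. Set $W:=\chi\,(f',\,f\cdot\nn-G)\circ\Psi$. Then $W_n=0$ on the boundary of the slab, and, omitting the composition with $\Psi$,
\begin{equation*}
|\nabla W-\chi\nabla f|\leq C_n\delta_0\,\chi|\nabla f|+C\big(|\nabla G|+(|f|+|G|)/r\big).
\end{equation*}
We apply \eqref{CZ} and absorb the first term on the right, by fixing $\delta_0$ small. This bounds $\|\nabla f\|_{q,\frac12D}$. Even reflections extend $f\circ\Psi$ to a cylinder of height $\approx r$ with comparable averaged norms. Morrey's inequality there bounds $[f]_{\frac12D}$, since $1-n/q\geq3/4$.

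For a half-cylinder, use $\Psi(x,s)=(x,a(x)+s)$ and cut off in $s$ as well. For a ball no flattening is needed.
\end{proof}

\begin{lemma}\label{local}
Let $D$ be a cell of size $r$ and $U:=1+\sup_D|u|$. Then
\begin{align}
r\|\nabla u\|_{8n,\frac12D}+[u]_{\frac12D}&\lesssim U,\label{loc1}\\
r\|\nabla^2p\|_{4n,\frac14D}+[\nabla p]_{\frac14D}&\lesssim U^2/r+\sup_D|\nabla p|.\label{loc2}
\end{align}
If $D$ is a neck then $|\partial_th|\lesssim rU$ in $D$.
\end{lemma}

\begin{proof}
We treat necks; the other cases are simpler. By \eqref{graph1} and incompressibility,
\begin{equation}\label{flux}
\partial_th+\dv(h\bar u)=0,\qquad\bar u(x):=\frac1h\int_a^bu'(x,y)\,dy.
\end{equation}
Testing with a bump function at scale $r$ shows that an average of $\partial_th$ is $O(hU/r)$. Since $|\nabla\partial_th|\lesssim1$, we get $|\partial_th|\lesssim rU$.

Apply Lemma \ref{divcurl} to $f=u$ and $G=\partial_ta+\theta\partial_th$. Here $|G|\lesssim1$ and $|\nabla G|\lesssim1+|\partial_th|/h\lesssim U/r$. With \eqref{vort}, this gives \eqref{loc1}.

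Next apply Lemma \ref{divcurl} in $\frac12D$ to $f=\nabla p$ and
\begin{equation}\label{Gp}
G=-\rho\big((1-\theta)Q_a(u')+\theta Q_b(u')\big),
\end{equation}
as allowed by \eqref{graph2}. Here $|G|\lesssim U^2$, $|\nabla G|\lesssim U^2/h+U|\nabla u|$ and $|\dv f|\lesssim|\nabla u|^2$. So \eqref{loc2} follows from \eqref{loc1}.
\end{proof}

\section{Proof of the main theorems, II: boundedness of the pressure}\label{Pressure}

Let $[\phi]_\gamma$ denote the largest of the H\"older seminorms of exponent $\gamma$ of $\phi$ on the components of $\Sigma$. For $\gamma=0$ this is the oscillation.

\begin{proposition}\label{global}
There is a constant $C_T$ such that, in both fluids and for all $t\in[0,T)$,
\begin{equation}\label{glob1}
\sup_{\Gamma_t}|p|\leq C_T,\qquad|u|\leq C_Tw^{-1/6},\qquad|\nabla p|\leq C_Tw^{-5/6}.
\end{equation}
Every boundary trajectory $X$ satisfies
\begin{equation}\label{glob2}
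\int_{t-\tau}^t|\dot X(s)|^2\,ds\leq C_T\qquad\text{ if }0\leq\tau\leq\min(t,1).
\end{equation}
The constant $C_T$ depends only on $T$ and $A,\Sigma,\sigma,g,\rho^1,\rho^2$. It is independent of $T$ if $\omega=0$.
\end{proposition}

We deduce this from two lemmas. The first is an elliptic estimate at fixed time. Let $\PP(t):=\max_j\sup_{\Gamma_t}|p^j|$, and let $\phi^j,\beta^j$ be as in \eqref{phi}.

\begin{lemma}\label{static}
Fix $t$, and let $M\geq1$ satisfy $[\phi^j(t)]_{2/3}+\|\beta^j(t)\|_{L^\infty}\leq M$ for $j=1,2$. Then
\begin{equation}\label{stat1}
|u|\lesssim Mw^{-1/6},\qquad|\nabla p|\lesssim(M^2+\PP)w^{-5/6}.
\end{equation}
Moreover, for every $\delta>0$ there is $C_\delta$, independent of $t$ and $T$, such that
\begin{equation}\label{stat2}
\PP\leq\delta M^2+C_\delta.
\end{equation}
\end{lemma}

The second uses the evolution on the interface.

\begin{lemma}\label{dynamic}
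Let $T'<T$ and $\PP_*:=\sup_{t\leq T'}\PP(t)$. For either fluid define $K\geq1$ by $K^2:=1+\PP_*+\sup_{t\leq T'}\|\beta(t)\|^2_{L^\infty}$. Then
\begin{equation}\label{dyn1}
K^2\leq C'_T(1+\PP_*),
\end{equation}
where $C'_T$ is independent of $T'$, and also of $T$ if $\omega=0$. For $0\leq\tau\leq t\leq T'$ and every boundary trajectory $X$,
\begin{equation}\label{dyn2}
[\phi(t)]_{2/3}\lesssim K,\qquad\int_{t-\tau}^t|\dot X|^2\,ds\lesssim K+K^2\tau.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{global}]
The number $\PP_*$ is finite because the solution is regular. By Lemma \ref{dynamic}, we can apply Lemma \ref{static} at every $t\leq T'$ with $M^2\approx C'_T(1+\PP_*)$. Then \eqref{stat2} gives $\PP_*\leq C\delta C'_T(1+\PP_*)+C_\delta$. Taking $\delta$ small bounds $\PP_*$, and hence $K$ and $M$, independently of $T'$. The conclusions follow from \eqref{stat1} and \eqref{dyn2}.
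\end{proof}

\subsection{Proof of Lemma \ref{static}} The quantities
\begin{equation*}
\Lambda:=\sup w^{1/6}|u|,\qquad\Pi:=\sup w^{5/6}|\nabla p|,
\end{equation*}
with suprema over both fluids, are finite. Fix $\xi$, and write $w=w(\xi)$ and $D=D(\xi)$. By \eqref{cell}, $U\lesssim(1+\Lambda)w^{-1/6}$.

\emph{Step 1: the velocity.} Suppose first that $w\leq\eps_1$, with $\eps_1$ small, so that $D$ is a neck and $\xi=(0,y)$. Let $\lambda<1/8$. On the lower sheet, consider the segment from $x=0$ to $x=\lambda re_i$. Since $v=d\phi+\beta$, the average of $v_i$ over this segment is $O(M(\lambda r)^{-1/3})$. By \eqref{graph1} and \eqref{loc1}, this average differs from $v_i(0)=u_i(0)$ by $O(\lambda^{3/4}U)$. Also $|u_y(0)|\lesssim1$, and $|u(\xi)-u(0)|\lesssim(h/r)^{3/4}U\lesssim r^{3/4}U$. Since $r\approx w^{1/2}$,
\begin{equation*}
w^{1/6}|u(\xi)|\leq C(\lambda^{3/4}+\eps_1^{3/8})(1+\Lambda)+C_\lambda M.
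\end{equation*}
We fix $\lambda$ and $\eps_1$ so that the coefficient of $1+\Lambda$ is at most $1/2$.

Suppose now that $w>\eps_1$. For small $\mu$ there is a ball of radius $\mu$ in $\frac14D$ with $\xi$ in its closure. The average of $u$ over it is $O(\mu^{-n/2})$, by Lemma \ref{weak}. So \eqref{loc1} gives
\begin{equation*}
|u(\xi)|\leq C_{\eps_1}\mu^{3/4}(1+\Lambda)+C\mu^{-n/2}.
\end{equation*}
Fixing $\mu$ small, we conclude that $\Lambda\leq(1+\Lambda)/2+CM$. Thus $\Lambda\lesssim M$.

\emph{Step 2: the pressure gradient.} The right-hand side of \eqref{loc2} is now $\lesssim(M^2+\Pi)w^{-5/6}$. We repeat Step 1, with new $\lambda,\eps_1,\mu$. In a neck, the average of $\partial_i[p(x,a(x))]$ over the same segment is $O(\PP/(\lambda r))$. Also $|\partial_yp(0)|\lesssim U^2$, by \eqref{graph2}. Hence, for $w\leq\eps_1$,
\begin{equation*}
w^{5/6}|\nabla p(\xi)|\leq C(\lambda^{3/4}+\eps_1^{3/8})(M^2+\Pi)+C_\lambda(M^2+\PP).
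\end{equation*}
For $w>\eps_1$, the average of $\nabla p$ against a smooth bump function on the ball of radius $\mu$ is $O(\mu^{-n-2})$, by Lemma \ref{weak}. So
\begin{equation*}
|\nabla p(\xi)|\leq C_{\eps_1}\mu^{3/4}(M^2+\Pi)+C\mu^{-n-2}.
\end{equation*}
As before, $\Pi\lesssim M^2+\PP$. This proves \eqref{stat1}.

\emph{Step 3: the pressure.} Let $\eps\leq\eps_0$ and $z_0\in\Gamma_t$, and use coordinates adapted to $z_0$. Move up the $y$-axis from $z_0$ until reaching a point $z_1\in\Gamma_t$ such that the segment of length $\eps$ above $z_1$ does not meet $\Gamma_t$. By Lemma \ref{stack} we cross at most $N$ sheets and $N$ layers, and each layer has thickness $h\leq\eps$. Across a sheet, $p$ jumps by $|J|\lesssim1$. Across a layer, by \eqref{neck} and \eqref{stat1}, it changes by at most
\begin{equation*}
Ch\cdot h^{-5/6}(M^2+\PP)\lesssim\eps^{1/6}(M^2+\PP).
\end{equation*}
The fluid above $z_1$ contains a ball of radius $\approx\eps$ tangent to $\Gamma_t$ at $z_1$. On this ball $|\nabla p|\lesssim\eps^{-5/6}(M^2+\PP)$. We compare $p(z_1)$ with a smooth average of $p$ over a smaller tangent ball, of radius $\mu$, and use Lemma \ref{weak}. Altogether,
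\begin{equation*}
\PP\leq C(\eps^{1/6}+\mu\eps^{-5/6})(M^2+\PP)+C\mu^{-n-1}.
\end{equation*}
Choosing $\eps$ small and then $\mu$ small gives \eqref{stat2}.\qed

\subsection{Proof of Lemma \ref{dynamic}} We have
\begin{equation}\label{Lbound}
\big|L(\al,\eta,s)-\tfrac12|\eta|_s^2\big|\lesssim1+|\eta|+\PP_*.
\end{equation}

\emph{Step 1: the bound on $\beta$.} We integrate \eqref{HJ} along the boundary trajectory that ends at $(\al,t)$. Since $\phi(\cdot,0)=0$, this gives $-\phi(\al,t)\leq C\int_0^t(1+\PP_*+\|\beta(s)\|_{L^\infty}^2)\,ds$. By \eqref{phi}, it follows that at each fixed $\al$
\begin{equation*}
\int_0^t|V(\al,s)|^2\,ds\lesssim\int_0^t\big(1+\PP_*+\|\beta(s)\|_{L^\infty}^2\big)\,ds.
\end{equation*}
By Lemma \ref{forms}, \eqref{data} and the Cauchy--Schwarz inequality,
\begin{equation*}
\|\beta(t)\|_{L^\infty}^2\lesssim1+t\sup|\omega|^2\int_0^t\big(1+\PP_*+\|\beta(s)\|_{L^\infty}^2\big)\,ds.
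\end{equation*}
Gronwall's inequality gives \eqref{dyn1}. We also record that
\begin{equation}\label{phit}
\partial_t\phi\leq CK^2,\qquad|\phi(\al,t)|\lesssim K^2t.
\end{equation}

\emph{Step 2: comparison of paths.} By \eqref{HJ} and \eqref{Lbound}, for any path $Y$ and any boundary trajectory $X$,
\begin{align}
\frac{d}{ds}\phi(Y(s),s)&\leq\tfrac12|\dot Y|_s^2+CK|\dot Y|+CK^2,\label{up}\\
\frac{d}{ds}\phi(X(s),s)&\geq\tfrac12|\dot X|_s^2-CK|\dot X|-CK^2.\label{down}
\end{align}
Let $X(t)=\al$, $\tau\leq t$ and $E:=\int_{t-\tau}^t|\dot X|^2\,ds$. By \eqref{down} and \eqref{phit},
\begin{equation}\label{Ebound}
\begin{split}
E&\leq C\big[\phi(\al,t)-\phi(X(t-\tau),t-\tau)\big]+CK^2\tau\\
&\leq C\big[\phi(\al,t-\tau)-\phi(X(t-\tau),t-\tau)\big]+C'K^2\tau.
\end{split}
\end{equation}

Let $\al'$ be a point at small distance $r$ from $\al$, and take $\tau:=r/K$. If $t\leq\tau$, then $|\phi(\al',t)-\phi(\al,t)|\lesssim Kr$ by \eqref{phit}. So assume $t>\tau$ and set $\ell:=(\tau E)^{1/2}$. The length of $X$ on $[t-\tau,t]$ is at most $\ell$. Apply \eqref{up} to a minimizing geodesic of constant speed from $X(t-\tau)$ to $\al$. The first line of \eqref{Ebound} then gives $E\lesssim1/\tau+K^2\tau$, so $\ell\lesssim1$.

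Choose a smooth vector field $Z$ on $\Sigma$, with $\|Z\|_{C^1}\lesssim r$, whose flow at time $1$ takes $\al$ to $\al'$. A constant field in a chart, multiplied by a cutoff, will do. Let $Y(s)$ be the image of $X(s)$ under the flow of $Z$ at time $(s-t+\tau)/\tau$. Then
\begin{equation*}
Y(t-\tau)=X(t-\tau),\qquad Y(t)=\al',\qquad|\dot Y|_s\leq(1+Cr)|\dot X|_s+CK.
\end{equation*}
We subtract \eqref{down} from \eqref{up} and integrate. Since $rE=K\ell^2\lesssim K\ell$,
\begin{equation}\label{compare}
\phi(\al',t)-\phi(\al,t)\leq C(rE+K\ell+K^2\tau)\lesssim K(\ell+r).
\end{equation}

\emph{Step 3: iteration.} The estimate \eqref{compare} and $\ell\lesssim1$ give $[\phi(t)]_0\lesssim K$ for all $t\leq T'$. With \eqref{Ebound}, which holds for every $\tau\leq t$, this proves the second bound in \eqref{dyn2}.

Suppose that $[\phi(t)]_\gamma\lesssim K$ for all $t\leq T'$ and some $\gamma\in[0,1)$. Then \eqref{Ebound}, with $\tau=r/K$, gives $\ell^2\lesssim r\ell^\gamma+r^2$. Hence $\ell\lesssim r^{1/(2-\gamma)}$, and \eqref{compare} gives $[\phi(t)]_{1/(2-\gamma)}\lesssim K$. Starting from $\gamma=0$ we obtain the exponent $1/2$, and then $2/3$.\qed

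\section{The main technical proposition}\label{MainProp}

Fix coordinates adapted to a point of $\Gamma_{t_0}$, and let $\RR_\eps:=\{|x|<\eps\}\times[t_0-\eps,t_0]$. Let $\LL$ be one of the two functions
\begin{equation*}
\LL(s)=1,\qquad\LL(s)=\log(e+1/s).
\end{equation*}

\begin{definition}\label{MainDef}
Let $0<\eps\leq\min(\eps_0,t_0)$. A sheet $a$ with $|a(0,t_0)|\leq r_0/4$ is \emph{$(\eps,B,\LL)$-regular} if the traces $\bar p(x,t):=p(x,a(x,t),t)$ from both sides satisfy, on $\RR_\eps$,
\begin{equation*}
|\nabla\bar p|\leq B,\qquad|\nabla\bar p(x,t)-\nabla\bar p(x',t)|\leq B|x-x'|\,\LL(|x-x'|)^2.
\end{equation*}
\end{definition}

By \eqref{jump} it suffices to check this from one side, at the cost of increasing $B$. In this section all constants may depend on $\eps$, $B$ and the constant $C_T$ of Proposition \ref{global}.

\begin{proposition}\label{TechProp}
Let $a<b$ be consecutive sheets, and assume that $a$ is $(\eps,B,\LL)$-regular. There are constants $\tau\in(0,\eps)$ and $C\geq1$ such that, if $h(0,t_0)\leq\tau$, then
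\begin{equation}\label{gap}
h(0,t_0)\gtrsim F(t_0-\tau)^C.
\end{equation}
If $\LL=1$ we can take $C=1$.
\end{proposition}

The proof uses two lemmas. In both, $a$ is $(\eps,B,\LL)$-regular, and $u,p,V,v$ refer to the fluid above $a$, with the sheet parametrized by $x$ as in \eqref{graph1}.

\begin{lemma}\label{speed}
(i) On the sheet $a$, over $\RR_{\eps/2}$, we have $|u|+|\nabla p|\lesssim1$.

(ii) If $(x,t)\in\RR_{\eps/4}$ and $h(x,t)\leq\eps_0$, then $|u|\lesssim1$ and $|\nabla p|\lesssim w^{-1/2}$ at all points $(x,y)$ with $a\leq y\leq b$.
\end{lemma}

\begin{lemma}\label{oleinik}
If $(x,t)$ and $(x+\zeta,t)$ belong to $\RR_{\eps/4}$, then
\begin{equation*}
\big(v(x+\zeta,t)-v(x,t)\big)\cdot\zeta\leq C|\zeta|^2\LL(|\zeta|).
\end{equation*}
\end{lemma}

We prove these lemmas in subsections \ref{subs1} and \ref{subs2}.

\begin{proof}[Proof of Proposition \ref{TechProp}]
Let $X(t)$ be the boundary trajectory on $a$ with $X(t_0)=0$. By Lemma \ref{speed} (i), for $\tau$ small it stays in $\{|x|<\eps/8\}$ on $[t_0-\tau,t_0]$. We claim that on this interval
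\begin{equation}\label{ODE}
\frac{d}{dt}h(X(t),t)\geq-Ch\,\LL(h)\qquad\text{ whenever }h=h(X(t),t)\leq\tau.
\end{equation}

Fix such a time and write $X=X(t)$. Let $D$ be the neck with $x_0=X$, and let $r$ be its size. For $\tau$ small, Lemma \ref{speed} (ii) applies throughout $D$, so $U\lesssim1$. By \eqref{loc1}, the vertical mean $\bar u$ in \eqref{flux} satisfies
\begin{equation}\label{ubar}
r^{1-n}\int_{|x-X|<r/2}|\bar u-V|\,dx\lesssim h\|\nabla u\|_{1,\frac12D}\lesssim h/r\lesssim r.
\end{equation}
Let $S:=I+\nabla a\otimes\nabla a$. By \eqref{graph1}, $v=SV+\partial_ta\,\nabla a$. Since $V$ is bounded, Lemma \ref{oleinik} gives
\begin{equation}\label{onesided}
\big(V(X+\zeta)-V(X)\big)\cdot S(X)\zeta\leq C|\zeta|^2\LL(|\zeta|).
\end{equation}

Let $\psi(X+\zeta):=\psi_0(\zeta\cdot S(X)\zeta/r^2)$. Here $\psi_0$ is smooth and nonincreasing, equal to $1$ near $0$, and equal to $0$ on $[1/5,\infty)$. The function $k:=\partial_th+V(X)\cdot\nabla h$ is bounded in $C^2$ as a function of $x$, and $k(X)$ is the left-hand side of \eqref{ODE}. Since $\psi$ is even about $X$,
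\begin{equation*}
\int\psi k\,dx=k(X)\int\psi\,dx+O(r^{n+1}).
\end{equation*}
On the other hand, \eqref{flux} gives
\begin{equation*}
\int\psi k\,dx=\int h\,(V-V(X))\cdot\nabla\psi\,dx+\int h\,(\bar u-V)\cdot\nabla\psi\,dx.
\end{equation*}
The gradient $\nabla\psi(X+\zeta)$ is a nonpositive multiple of $S(X)\zeta$, with factor $O(r^{-2})$. So the first integral is at least $-Chr^{n-1}\LL(r)$, by \eqref{onesided}. The second is $O(hr^{n-1})$, by \eqref{ubar}. Since $\int\psi\approx r^{n-1}$ and $r^2\approx h$, this proves \eqref{ODE}.

We integrate \eqref{ODE} from the last time at which $h(X(t),t)=\tau$, or from $t_0-\tau$ if there is no such time. If $\LL=1$, then $h$ decreases at most by a bounded factor. In the other case $\log(e+1/h)$ increases at most by a bounded factor. Now \eqref{gap} follows from \eqref{hF} and $F\lesssim1$.
\end{proof}

\subsection{Proof of Lemma \ref{speed}}\label{subs1} Consider a boundary trajectory in $\RR_\eps$. Its acceleration is $-\nabla p/\rho$. The tangential part of the acceleration is $O(1)$ by assumption, and the normal part is $O(1+|u|^2)$ by \eqref{graph2}. The normal part of $u$ is $O(1)$. Therefore, along the trajectory,
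\begin{equation*}
\Big|\frac{d}{dt}|u|^2\Big|\lesssim1+|u|^2.
\end{equation*}
Suppose that $|u|$ takes a large value $U_0$ at a point of $\RR_{\eps/2}$. Follow the trajectory backward from this point for a time $c\eps/U_0$, with $c$ small. It stays in $\RR_\eps$, and $|u|\approx U_0$ along it. In the parametrization $z$ its speed is $\approx|u-\partial_tz|\approx U_0$. So \eqref{glob2} gives $\eps U_0\lesssim1$. The bound on $\nabla p$ now follows from \eqref{graph2}. This proves (i).

For (ii), consider the neck with $x_0=x$. By \eqref{glob1}, the right-hand sides of \eqref{loc1} and \eqref{loc2} are $O(r^{-1/3})$ and $O(r^{-5/3})$. Since $h/r\approx r$, part (i) gives, on the vertical segment,
\begin{equation*}
|u|\lesssim1+r^{3/4-1/3}\lesssim1,\qquad|\nabla p|\lesssim1+r^{3/4-5/3}\lesssim1/r.
\end{equation*}
This proves (ii), because $w\approx r^2$.\qed

\subsection{Proof of Lemma \ref{oleinik}}\label{subs2} In the parametrization by $x$,
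\begin{equation*}
L(x,\eta,s)=\tfrac12|\eta|^2+\tfrac12(\partial_ta+\eta\cdot\nabla a)^2-\bar p/\rho.
\end{equation*}
Along a boundary trajectory $v=\partial_\eta L$, and the tangential part of the Euler equation reads $\frac{d}{ds}v=\partial_xL$.

\emph{Step 1: an averaged inequality.} Let $\tau:=\tau_0/\LL(|\zeta|)$, with $\tau_0$ small, and let $X$ be the boundary trajectory with $X(t)=x$. For $\lambda\in[0,1]$ and $s\in[t-\tau,t]$ define
\begin{equation*}
Y_\lambda(s):=X(s)+\lambda\,\frac{s-t+\tau}{\tau}\,\zeta,\qquad e(\lambda):=\int_{t-\tau}^t|\dot Y_\lambda-V(Y_\lambda,s)|_s^2\,ds.
\end{equation*}
By Lemma \ref{speed} (i), these paths stay in $\RR_{\eps/2}$ and have bounded speed. Note that $e(0)=0$. Let $\mathcal A(\lambda):=\int_{t-\tau}^tL(Y_\lambda,\dot Y_\lambda,s)\,ds$. We expand $L$ around $(X,\dot X)$ and integrate the linear term by parts. By Definition \ref{MainDef} and the $C^3$ bound on $a$,
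\begin{equation*}
\big|\mathcal A(\lambda)-\mathcal A(0)-\lambda v(x,t)\cdot\zeta\big|\lesssim|\zeta|^2\big(1/\tau+\tau\LL(|\zeta|)^2\big)\lesssim|\zeta|^2\LL(|\zeta|).
\end{equation*}

Apply Stokes' theorem to $\Theta$ on the surface $\{(Y_\mu(s),s):0\leq\mu\leq\lambda\}$. Its boundary consists of $Y_0$, $Y_\lambda$ and a segment at time $t$. By \eqref{theta} and \eqref{vort},
\begin{equation*}
\int_0^\lambda v(x+\mu\zeta,t)\cdot\zeta\,d\mu\leq\mathcal A(\lambda)-\mathcal A(0)-\tfrac12e(\lambda)+C|\zeta|\int_0^1e(\mu)^{1/2}\,d\mu.
\end{equation*}
We integrate in $\lambda\in[0,1]$. The term $-\frac12\int e$ then absorbs the last term, by Young's inequality, and we obtain
\begin{equation}\label{averaged}
\int_0^1(1-\mu)\big(v(x+\mu\zeta,t)-v(x,t)\big)\cdot\zeta\,d\mu\leq C|\zeta|^2\LL(|\zeta|).
\end{equation}

\emph{Step 2: removing the average.} Let $f(\mu):=v(x+\mu\zeta,t)\cdot\zeta$. Choose $0\leq\mu_1\leq\mu_2\leq1$ that maximize $m:=f(\mu_2)-f(\mu_1)$. We may assume $m>0$. Let $\tilde f(\mu):=f(\mu_1+\mu(\mu_2-\mu_1))$. We apply \eqref{averaged} to the segment between $x+\mu_1\zeta$ and $x+\mu_2\zeta$, once in each direction. Since $s\LL(s|\zeta|)\lesssim\LL(|\zeta|)$ for $s\leq1$, both
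\begin{equation*}
\int_0^12(1-\mu)\tilde f(\mu)\,d\mu-\tilde f(0)\qquad\text{ and }\qquad\tilde f(1)-\int_0^12\mu\tilde f(\mu)\,d\mu
\end{equation*}
are at most $C|\zeta|^2\LL(|\zeta|)$. Adding them,
\begin{equation*}
m\leq C|\zeta|^2\LL(|\zeta|)+\int_{1/2}^12(2\mu-1)\big(\tilde f(\mu)-\tilde f(1-\mu)\big)\,d\mu\leq C|\zeta|^2\LL(|\zeta|)+\frac m2.
\end{equation*}
Since $f(1)-f(0)\leq m$, the lemma follows.\qed

\section{Proof of the main theorems, III: completion of the proof}\label{Completion}

\subsection{The pressure next to a thick layer} We first show that a sheet is regular if there is enough fluid on one side of it.

\begin{lemma}\label{thick}
Let $0<\eps\leq\min(\eps_0,t_0)$ and let $a$ be a sheet with $|a(0,t_0)|\leq r_0/4$. Assume that no other sheet passes within distance $\eps$ below $a$ at $(0,t_0)$. Then $a$ is $(c\eps,B,\LL)$-regular, with $\LL(s)=\log(e+1/s)$, $c\approx1$ and $B=B(\eps,C_T)$. If $\omega=0$ and $\|z\|_{C^6}\leq A$, we can take $\LL=1$.
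\end{lemma}

\begin{proof}
In this proof constants may depend on $\eps$ and $C_T$, and $\LL(s)=\log(e+1/s)$. The gap below $a$ is at least $\eps/2$ over $\RR_{c\eps}$. Fix a point of the sheet over $\RR_{c\eps}$, and use coordinates adapted to it, oriented so that the thick side is now above. That side contains a half-cylinder of size $\approx\eps$ on which $w\gtrsim\eps$. There $|u|+|\nabla p|\lesssim1$, by \eqref{glob1}.

If $\omega=0$ and $\|z\|_{C^6}\leq A$, we apply the Schauder estimates for the Neumann problem, first to a potential of $u$ and then to $p$, using \eqref{graph1}--\eqref{graph2}. They bound $\nabla^2p$, which proves the last assertion.

In general we use Campanato's iteration \cite{Cam}. Let $\Psi(x,y):=(x,a(x)+y)$, let $B_s$ be the ball of radius $s$ at the origin, and let $D_s:=\Psi(B_s\cap\{y>0\})$. By Lemma \ref{local} there is $R\approx\eps$ with $\|\nabla u\|_{8n,D_R}+\|\nabla^2p\|_{4n,D_R}\lesssim1$.

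\emph{Claim.} Let $q\in\{4n,8n\}$ and $k\in\{0,1\}$. Assume that $f\cdot\nn=G$ on the sheet, that $|f|+\|\nabla f\|_{q,D_R}\lesssim1$, and that for all $s\leq R$
\begin{equation*}
\|\curl f\|_{q,D_s}+\|\nabla G\|_{q,D_s}+\inf_{c\in\R}\|\dv f-c\|_{q,D_s}\lesssim\LL(s)^k.
\end{equation*}
Then for each $s\leq R$ there is a constant matrix $M_s$ with
\begin{equation*}
\|\nabla f-M_s\|_{q,D_s}\lesssim\LL(s)^k,\qquad|M_s|\lesssim\LL(s)^{k+1}.
\end{equation*}

To prove this, let $W:=(f',f\cdot\nn-G)\circ\Psi$. On the upper half of $B_s$,
\begin{equation*}
|\nabla W-(\nabla f)\circ\Psi|\lesssim\big(s|\nabla f|+|f|+|\nabla G|\big)\circ\Psi.
\end{equation*}
The right-hand side has averaged $L^q$ norm $O(\LL(s)^k)$, because $s\|\nabla f\|_{q,D_s}\lesssim s^{1-n/q}$. Extend $W$ to $B_R$ by reflection, with $W_n$ odd and the other components even. The divergence is then even, so for a suitable constant $c$,
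\begin{equation*}
\|\curl W\|_{q,B_s}+\|\dv W-c\|_{q,B_s}\lesssim\LL(s)^k.
\end{equation*}
Truncate these two quantities to $B_s$, and use the identity $\Delta W=\nabla\dv W+\dv\curl W$ and the Calder\'on--Zygmund inequality. We obtain $W=W_1+W_2$, where $\|\nabla W_1\|_{q,B_s}\lesssim\LL(s)^k$ and $W_2$ is harmonic in $B_s$. Hence $O(s):=\inf_M\|\nabla W-M\|_{q,B_s}$ satisfies
\begin{equation*}
O(\mu s)\leq C\mu\,O(s)+C_\mu\LL(s)^k\qquad\text{ for }\mu\leq1/2.
\end{equation*}
Fixing $\mu$ small and iterating gives $O(s)\lesssim\LL(s)^k$. Let $M_s$ be the average of $\nabla W$ over $B_s$. Summing $|M_{s/2}-M_s|\lesssim O(s)$ over dyadic scales gives $|M_s|\lesssim\LL(s)^{k+1}$, and the claim follows.

We apply the claim first to $f=u$ and $G=\partial_ta$, with $q=8n$ and $k=0$. It shows that
\begin{equation*}
\|\nabla u\|_{8n,D_s}\lesssim\LL(s),\qquad\|\tr(\nabla u)^2-\tr M_s^2\|_{4n,D_s}\lesssim\LL(s).
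\end{equation*}
So we can apply it again to $f=\nabla p$ and $G=-\rho Q_a(u')$, with $q=4n$ and $k=1$. This gives $\|\nabla^2p\|_{4n,D_s}\lesssim\LL(s)^2$. By Morrey's inequality, the oscillation of $\nabla p$ on $D_s$ is $O(s\LL(s)^2)$. The point on the sheet was arbitrary, so the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{MainThm}} Suppose that \eqref{quant} fails. Then there is a sequence of solutions, with the same $A$, $T$ and parameters, whose chord-arc constants satisfy $\inf_tF_k(t)\to0$. By \eqref{zsmooth}, the maps $z_k$ extend to $t=T$, and a subsequence converges in $C^2(\Sigma\times[0,T])$. Hence $F_k$ converges uniformly to a continuous function $F_\infty$. We have $F_\infty(0)\geq1/A$, and $F_\infty$ vanishes somewhere. Let $T_*>0$ be its first zero, and choose $t_k<T_*$ with $t_k\to T_*$.

Then $F_k(t_k)\to0$. By \eqref{Fh} there are coordinates, adapted at time $t_k$, in which at least two sheets have heights at $(0,t_k)$ tending to $0$. After passing to a subsequence, the number of sheets is constant and all of these heights converge. Let $a$ be the lowest sheet whose height tends to $0$, and let $b$ be the next one. Then $h_k(0,t_k)\to0$. Moreover, there is $\eps>0$ such that, for $k$ large, no sheet passes within distance $\eps$ below $a$ at $(0,t_k)$. We may take $\eps\leq\min(\eps_0,T_*/2)$.

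Lemma \ref{thick} and Proposition \ref{TechProp} now apply, with constants independent of $k$. They give
\begin{equation*}
h_k(0,t_k)\gtrsim F_k(t_k-\tau)^C\longrightarrow F_\infty(T_*-\tau)^C>0.
\end{equation*}
This contradiction proves the theorem.\qed

\subsection{The pressure across a thin irrotational layer} For part (b) of Theorem \ref{RateThm} we need to carry regularity from one sheet to the next.

\begin{lemma}\label{transmit}
Assume that $\omega=0$ and $\|z\|_{C^6}\leq A$. Let $D$ be a neck of size $r$ with $x_0=0$ and $\nabla b(0)=0$. Assume that $|u|\lesssim1$ and $|\nabla p|\lesssim1/r$ in $D$. Then the function $d(x):=p(x,b(x))-p(x,a(x))$ satisfies
\begin{equation*}
|\nabla d(0)|+|\nabla^2d(0)|\lesssim1.
\end{equation*}
\end{lemma}

\begin{proof}
By elliptic regularity, $u$ and $\nabla p$ belong to $W^{4,q}(D)$ for all $q<\infty$. Let $m:=\nabla a+\theta\nabla h$, so that $\nn=(-m,1)$, and let $\TT_i:=r(\partial_{x_i}+m_i\partial_y)$. These are the vector fields $r\partial_{x_i}$ in the coordinates $(x,\theta)$. They commute and are tangent to both sheets. In $D$ we have $h\approx r^2$ and, by \eqref{glaeser} and Lemma \ref{local}, $|\nabla a|+|\nabla h|+|\partial_th|\lesssim r$. Hence, for multi-indices with $|\kk|\leq3$,
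\begin{equation}\label{mbounds}
|\TT^\kk m|+|\TT^\kk\partial_th|\lesssim r,\qquad|\nabla\TT^\kk m|\lesssim1/r.
\end{equation}

We have $[\partial_l,\TT_i]=r(\partial_lm_i)\partial_y$. So $\nabla\TT^\kk f-\TT^\kk\nabla f$ is a combination, with bounded coefficients, of terms $\nabla\TT^{\kk'}f$ with $|\kk'|<|\kk|$. If $f\cdot\nn=G$ on the sheets, then on the sheets $\TT^\kk f\cdot\nn$ equals $\TT^\kk G$ plus a combination of terms $\TT^{\kk'}f\cdot\TT^{\kk-\kk'}\nn$ with $|\kk'|<|\kk|$. We can therefore apply Lemma \ref{divcurl} to $\TT^\kk f$, successively in $|\kk|$. Let
\begin{equation*}
\mathcal N_q(f,D'):=\sum_{|\kk|\leq3}\big(\|\TT^\kk f\|_{q,D'}+r\|\nabla\TT^\kk f\|_{q,D'}\big).
\end{equation*}
For curl-free $f$ and $D'=\lambda D$, with $\lambda$ fixed, we obtain
\begin{equation*}
\mathcal N_q(f,\tfrac1{16}D')\lesssim\|f\|_{q,D'}+\mathcal N_q(G,D')+r\sum_{|\kk|\leq3}\|\TT^\kk\dv f\|_{q,D'}.
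\end{equation*}

Take first $f=u$ and $G=\partial_ta+\theta\partial_th$. By \eqref{mbounds}, $\mathcal N_{8n}(G,D)\lesssim1$, so $\mathcal N_{8n}(u,\frac1{16}D)\lesssim1$. Morrey's inequality gives $|\TT^\kk u|\lesssim1$ on $\frac1{16}D$ for $|\kk|\leq3$. Next take $f=\nabla p$, with $G$ as in \eqref{Gp}. On $\frac1{16}D$ we have $|\TT^\kk G|\lesssim1$, $\mathcal N_{4n}(G)\lesssim1/r$ and $\|\TT^\kk\Delta p\|_{4n}\lesssim1/r^2$. So on $D'':=\frac1{256}D$, for $|\kk|\leq3$,
\begin{equation}\label{highp}
|\TT^\kk\nabla p|\lesssim1/r,\qquad\|\nabla\TT^\kk\nabla p\|_{4n,D''}\lesssim1/r^2.
\end{equation}

On the lower sheet $\partial_yp=G+m\cdot\nabla_xp$. So $|\TT^\kk\partial_yp|\lesssim1$ there, by \eqref{mbounds} and \eqref{highp}. Integrating in $y$ and using \eqref{highp} again, we get $\|\TT^\kk\partial_yp\|_{4n,D''}\lesssim1+h/r^2\lesssim1$. Now
\begin{equation*}
d=h\,e,\qquad e(x):=\int_0^1\partial_yp\big(x,a(x)+\theta h(x)\big)\,d\theta.
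\end{equation*}
We have shown that $(r\partial_x)^\kk e$ is $O(1)$ in the averaged $L^{4n}$ norm for $|\kk|\leq3$. By Morrey's inequality in $x$, it is $O(1)$ pointwise for $|\kk|\leq2$. Since $(r\partial_x)^\kk h=O(r^2)$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{RateThm}} Since $\omega=0$, the constant $C_T$ does not depend on $T$, and neither does any constant below. By \eqref{zsmooth} and \eqref{data}, there is $t_1\approx1$ such that $F\geq1/(2A)$ for $t\leq t_1$. We claim that
\begin{equation}\label{C2}
\|p^1\circ z(t)\|_{C^2(\Sigma)}+\|p^2\circ z(t)\|_{C^2(\Sigma)}\lesssim1\qquad\text{ for }t\geq t_1/2.
\end{equation}
The functions themselves are bounded by \eqref{glob1}, so we only have to bound their derivatives.

In case (a), the field $V^1$ is bounded in $C^2$, and
\begin{equation*}
d(p^1\circ z)=-\rho^1\big(\partial_t(u^1\circ z)+V^1\cdot\nabla_\al(u^1\circ z)\big)\cdot dz.
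\end{equation*}
The right-hand side is bounded in $C^1$, and \eqref{C2} follows using \eqref{jump}.

In case (b), fix $t_0\geq t_1/2$ and $z_0\in\Gamma_{t_0}$, and use adapted coordinates. Move down the $y$-axis from $z_0$ to the first sheet that has a gap of at least $\min(\eps_0,t_1/2)$ below it. By Lemma \ref{thick}, this sheet is $(\eps,B,1)$-regular with $\eps,B\approx1$. There are at most $N$ sheets between it and $z_0$. So it suffices to show that if $a$ is $(\eps,B,1)$-regular, then the next sheet $b$ is $(\tilde\eps,\tilde B,1)$-regular, with $\tilde\eps,\tilde B$ depending only on $\eps,B$.

Let $\eps'$ be much smaller than $\eps^2$. If $h(0,t_0)\geq\eps'$, we apply Lemma \ref{thick} to $b$. Otherwise, by \eqref{glaeser}, $h(x,t)\lesssim\eps'+|x|^2$ for $t\in[t_0-\eps',t_0]$. Take any point of $b$ over $\RR_{\eps'}$, and use coordinates adapted to it. The neck below this point has size $\lesssim\sqrt{\eps'}$, so it lies in the region covered by Lemma \ref{speed} (ii). Hence Lemma \ref{transmit} applies. The trace of $p$ on $a$ has bounded first and second derivatives, so the same is true of its trace on $b$ at the chosen point. This proves \eqref{C2}.

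By \eqref{C2}, for $t_0\geq t_1$ every sheet through the origin of adapted coordinates is $(\eps,B,1)$-regular, with fixed $\eps,B\approx1$ and $\eps\leq t_1/2$. If $F(t_0)$ is small, then \eqref{Fh} and Proposition \ref{TechProp} give
\begin{equation*}
F(t_0)\gtrsim h(0,t_0)\gtrsim F(t_0-\tau),
\end{equation*}
with a fixed $\tau\approx1$, $\tau\leq t_1$. If $F(t_0)$ is not small, then $F(t_0)\gtrsim F(t_0-\tau)$ as well, because $F\lesssim1$. Iterating at most $t/\tau$ times brings us to the interval $[0,t_1]$, where $F\geq1/(2A)$. This proves \eqref{rate}.\qed

\end{document}
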